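# Mesoscopic fluctuations of orthogonal polynomial ensembles are Gaussian at Lebesgue points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the mesoscopic central limit theorem for the orthogonal polynomial ensemble of an arbitrary measure, on all mesoscopic scales, at every Lebesgue point where the density is positive. Nothing is assumed about the recurrence coefficients. We also remove both regularity hypotheses from the Breuer–Duits comparison theorem and find the sharp perturbation size in it. Both results come from an exact description of the fluctuations by two Weyl functions. It also gives a necessary and sufficient condition for the central limit theorem, and shows that local convergence to the sine process implies it.

## 1. Introduction

Let $\mu$ be a probability measure on $\mathbb R$ with infinite support and finite moments. Its orthonormal polynomials satisfy
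$$xp_k=a_{k+1}p_{k+1}+b_{k+1}p_k+a_kp_{k-1},$$
and we put $K_n(x,x')=\sum_{k<n}p_k(x)p_k(x')$. The orthogonal polynomial ensemble (OPE) of size $n$ is the law of $(\lambda_1,\dots,\lambda_n)$ proportional to $\prod_{i<j}(\lambda_i-\lambda_j)^2\prod_j d\mu(\lambda_j)$. Write
$$X(f)=\sum_jf(\lambda_j)-\mathbb E\sum_jf(\lambda_j).$$

A *scaling* is a sequence $(\mu_n,x_n,\varepsilon_n)$ of such measures, real centres and positive lengths. We write $X_n(f)$ for $X\big(f((\cdot-x_n)/\varepsilon_n)\big)$ in the OPE of size $n$ of $\mu_n$. We call $\varepsilon_n$ *mesoscopic* if $\varepsilon_n\to0$ and $n\varepsilon_n\to\infty$.

Test functions come from the Besov space $\mathcal B$ of functions $f(x)=\frac1{2\pi}\int\hat f(\xi)e^{ix\xi}d\xi$ with
$$\|f\|_{\mathcal B}=\sum_{j\in\mathbb Z}\Big(\int_{2^j\le|\xi|<2^{j+1}}|\xi||\hat f(\xi)|^2d\xi\Big)^{1/2}<\infty .$$
It contains $H^s(\mathbb R)$ continuously for every $s>1/2$, and so it contains $C_c^1(\mathbb R)$. Put
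$$\sigma_f^2=\frac1{4\pi^2}\iint\Big|\frac{f(x)-f(x')}{x-x'}\Big|^2dx\,dx'=\frac1{4\pi^2}\int|\xi||\hat f(\xi)|^2d\xi .$$
Then $\|f\|_\infty+\sigma_f\le C\|f\|_{\mathcal B}$. We say that **the CLT holds** for a scaling if $X_n(f)\to N(0,\sigma_f^2)$, in distribution and with all moments, for every real $f\in\mathcal B$.

### Previous results

Breuer and Duits [BD] compared two fixed measures $\mu,\mu^0$ whose recurrence coefficients differ by $O(k^{-\beta})$. They assumed that, near $x_0$,

1. $\mu^0$ is absolutely continuous with bounded density, and
2. the orthonormal polynomials of $\mu^0$ are uniformly bounded.

Their proof also uses boundedness of the Jacobi matrices. They showed that the moments of $X_n(f)$ agree asymptotically for $f\in C_c^1$ and $\varepsilon_n=n^{-\alpha}$, $\alpha<\beta$. They deduced the central limit theorem for $\alpha<\beta$ when the coefficients converge at rate $O(k^{-\beta})$. They asked whether regularity of $\mu$, or monotonicity of the perturbation, allows a weaker rate condition, and whether supports with several intervals can be treated.

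Lambert [La] proved the central limit theorem for weights $e^{-nQ}$ with $Q$ real analytic and any number of cuts. His general criterion requires sine-kernel asymptotics across the whole mesoscopic window, with a power-saving error. Bekerman and Lodhia [BL] and Peilen [P] treated log-gases at any temperature, for potentials with several derivatives and under global assumptions on the equilibrium measure. Peilen reaches all mesoscopic scales. Ofner [O] treated sparse decaying perturbations of constant coefficients. There are related results on the unit circle [BO] and at edges [Li], which we do not consider.

On the microscopic scale, a local condition on $\mu$ at one point suffices for universality [ELS, ELW]. To my knowledge no mesoscopic result of that kind was known.

### New results

Write $d\mu=\mu'(x)dx+d\mu_s$ with $\mu_s$ singular. Call $x_0$ a *Lebesgue point* if
$$\int_{|x-x_0|<\varepsilon}|\mu'(x)-\mu'(x_0)|\,dx+\mu_s\big((x_0-\varepsilon,x_0+\varepsilon)\big)=o(\varepsilon).$$

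**Theorem 1.** *Let $x_0$ be a Lebesgue point of $\mu$ with $\mu'(x_0)>0$. If $\varepsilon_n\to0$ and $\varepsilon_nK_n(x_0,x_0)\to\infty$, then the CLT holds for $(\mu,x_0,\varepsilon_n)$. If $\mu$ has compact support, it holds for every mesoscopic $\varepsilon_n$.*

So for every compactly supported measure, the CLT holds on all mesoscopic scales at almost every point where $\mu'>0$. The support is otherwise arbitrary, and the recurrence coefficients need not converge. By [ELS], the sine kernel appears at scale $1/(\mu'(x_0)K_n(x_0,x_0))$, so the theorem covers every scale between the microscopic and the global one.

In the next theorem, $a_k,b_k$ and $a_k^0,b_k^0$ are the coefficients of $\mu_n$ and $\mu_n^0$. They may depend on $n$.

**Theorem 2.** *Let $\varepsilon_n$ be mesoscopic and let $x_n\in\mathbb R$ be arbitrary. Suppose that $a_k^0\le A$ for $k\le2n$, with $A$ independent of $n$, and that for every $L$*
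$$\max_{|k-n|\le L/\varepsilon_n}\big(|a_k-a_k^0|+|b_k-b_k^0|\big)=o(\varepsilon_n).$$
*Then the statistics of the scalings $(\mu_n,x_n,\varepsilon_n)$ and $(\mu_n^0,x_n,\varepsilon_n)$ satisfy $\mathbb EX_n(f)^q-\mathbb EX_n^0(f)^q\to0$ for all $f\in\mathcal B$ and $q\in\mathbb N$.*

For fixed measures and $\varepsilon_n=n^{-\alpha}$, this removes hypotheses 1 and 2 from the main theorem of [BD] and weakens the rate to $o(k^{-\alpha})$. Theorem 5 shows that $o$ cannot be replaced by $O$.

Let $g_z(x)=1/(z-x)$ for $z\notin\mathbb R$.

**Theorem 3.** *(a) For every $\mu$ and $n$,*
$$\mathbb E|X(g_z)|^2\le\frac1{4(\operatorname{Im}z)^2},\qquad \big(\mathbb E|X(f)|^q\big)^{1/q}\le C_q\|f\|_{\mathcal B},$$
*where $C_q$ depends only on $q$.*

*(b) The CLT holds for a scaling if and only if $\mathbb E|X_n(g_z)|^2\to1/(4(\operatorname{Im}z)^2)$ for all $z$ in some nonempty open subset of the upper half-plane.*

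**Theorem 4.** *Consider any scaling. Suppose that for almost every $t\in\mathbb R$ there are positive $\delta_n(t)=o(\varepsilon_n)$ such that the point process $\{(\lambda_j-x_n-\varepsilon_nt)/\delta_n(t)\}_j$ converges in distribution to the sine process of density one. Then the CLT holds.*

No rate of convergence and no uniformity in $t$ are needed. For example, let $d\mu_n\propto e^{-nQ}dx$ with $Q$ continuous and $Q(x)/\log|x|\to\infty$ as $|x|\to\infty$. Suppose that, near $x_0$, $Q$ is $C^1$ and its equilibrium measure has a positive continuous density. By [LL, Theorem 1.1] and [T], the correlation kernel, rescaled at a scale of order $1/n$, converges locally uniformly to the sine kernel, uniformly for centres near $x_0$. Theorem 4 therefore gives the CLT at $x_0$ on all mesoscopic scales.

**Theorem 5.** *Let $\mu$ be fixed, with $d_k:=|a_k-1|+|b_k|\to0$.*

*(a) Let $\varepsilon_n$ be mesoscopic. The CLT holds at every $x_0\in(-2,2)$ if, for every $L$,*
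$$\sum_{|k-n|\le L/\varepsilon_n}\big(|a_{k+1}-a_k|+|b_{k+1}-b_k|\big)\to0 .$$

*(b) If $\sum d_k^2<\infty$, then at almost every $x_0\in(-2,2)$ the CLT holds on all mesoscopic scales.*

*(c) For each $\beta\in(0,1)$ and $x_0\in(-2,2)$ there is a $\mu$ with $d_k=O(k^{-\beta})$ for which the CLT fails at $x_0$ on the scale $n^{-\beta}$. If $\beta\le1/2$, there is one such $\mu$ for which it fails at every $x_0\in(-2,2)$.*

Part (a) contains the central limit theorems of [BD] and [O], and covers monotone coefficients on all scales. Parts (b) and (c) show that, at almost every point, the restriction $\alpha<\beta$ of [BD] can be dropped exactly when $\beta>1/2$.

**Method and credit.** The fluctuations are determined by two analytic functions $u$ and $v$. If $u=\bar v$ in a scaling limit, both must be constant, and this gives the Gaussian law. The proof that $u\approx\bar v$ at Lebesgue points is a local version of the argument of Breimesser and Pearson [BP] behind Remling's theorem [R]. It uses an estimate for Schur functions in the style of Khrushchev [K]. Lemma 6 is the classical Weyl–Carleman estimate, and Lemma 7 is known [SF, BOS]. We include their short proofs.

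## 2. The two Weyl functions

On each half-plane $\mathbb C_\pm$ we use the metric $\rho(\zeta,\zeta')=|\zeta-\zeta'|/|\zeta-\overline{\zeta'}|$. Holomorphic maps between half-planes do not increase $\rho$. With $\phi(\zeta)=(\zeta-i)/(\zeta+i)$ we have
$$\rho(\zeta,\zeta')\le\frac{|\zeta-\zeta'|}{2\sqrt{\operatorname{Im}\zeta\operatorname{Im}\zeta'}},\qquad|\phi(\zeta)-\phi(\zeta')|\le2\rho(\zeta,\zeta')\ \text{ on }\mathbb C_+.\tag{1}$$

Set $a_0=1$. A *solution at $z$* is a sequence $(\psi_k)_{k\ge-1}$ with
$$z\psi_k=a_{k+1}\psi_{k+1}+b_{k+1}\psi_k+a_k\psi_{k-1}\qquad(k\ge0).$$
Two solutions are $p_k(z)$, with $p_{-1}=0$, and $h_k(z)=\int p_kg_z\,d\mu$, with $h_{-1}=1$. Put
$$[\psi]_k=\frac{a_k\psi_k}{\psi_{k-1}},\qquad W_k(\psi,\chi)=a_k(\psi_k\chi_{k-1}-\psi_{k-1}\chi_k),\qquad F_k(\psi)=a_k\operatorname{Im}(\psi_k\overline{\psi_{k-1}}).$$
Then $\operatorname{Im}[\psi]_k=F_k(\psi)/|\psi_{k-1}|^2$, and
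$$[\psi]_{k+1}=\Phi_k([\psi]_k),\qquad\Phi_k(\zeta)=z-b_{k+1}-a_k^2/\zeta.$$

If $\psi$ is a solution at $w$ and $\chi$ is a solution at $z$, the recurrence gives
$$W_{k+1}(\psi,\chi)-W_k(\psi,\chi)=(w-z)\psi_k\chi_k.\tag{2}$$
For $w=z$ the Wronskian $W=W_k$ is therefore constant, and $W(p,h)=1$.

Let $y=\operatorname{Im}z>0$. Applying (2) to a solution at $z$ and its conjugate gives $F_{k+1}(\psi)-F_k(\psi)=y|\psi_k|^2$. Since $F_0(p)=0$ and $F_0(h)=-y\int|g_z|^2d\mu$,
$$F_k(p)=y\sum_{j<k}|p_j(z)|^2,\qquad F_k(h)=-y\Big(\int|g_z|^2d\mu-\sum_{0\le j<k}|h_j(z)|^2\Big).\tag{3}$$
The last bracket is the squared distance in $L^2(\mu)$ from $g_z$ to the polynomials of degree less than $k$. It is positive and at least $|h_k(z)|^2$.

For the OPE of size $n$, define
$$u=[p]_n,\qquad v=[h]_n.$$
These functions are holomorphic on $\mathbb C\setminus\mathbb R$ and commute with complex conjugation. By (3), $u(\mathbb C_+)\subset\mathbb C_+$ and $v(\mathbb C_+)\subset\mathbb C_-$, with
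$$\operatorname{Im}u\ge y,\qquad|\operatorname{Im}v|\ge y|v|^2/a_n^2.\tag{4}$$
Finally, set
$$M(z,w)=\frac{u(w)-v(z)}{u(z)-v(z)}=1+\frac{u(w)-u(z)}{u(z)-v(z)},\qquad r(z)=\rho\big(u(z),\overline{v(z)}\big).\tag{5}$$

**Lemma 6.** *Let $\psi,\chi$ be nonzero solutions at $z\in\mathbb C_+$, and let $l\ge0$. Suppose that either $l\le n-2$ and $F_l(\psi),F_l(\chi)\ge0$, or $l\ge n+2$ and $F_l(\psi),F_l(\chi)\le0$. Then*
$$\rho([\psi]_n,[\chi]_n)\le\frac{|W(\psi,\chi)|}{2\sqrt{F_n(\psi)F_n(\chi)}}\le\Big(y\sum_k a_k^{-1}\Big)^{-1},$$
*where the sum is over $k$ strictly between $l$ and $n$.*

*Proof.* Let $\|\cdot\|$ be the $\ell^2$ norm over $\min(l,n)\le k<\max(l,n)$. The numbers $F_n(\psi)$ and $F_n(\chi)$ have the same sign, and $|F_n(\psi)|\ge y\|\psi\|^2>0$, and likewise for $\chi$. The first inequality follows from (1), since $[\psi]_n-[\chi]_n=W/(\psi_{n-1}\chi_{n-1})$. The second follows from
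$$|W|\sum_ka_k^{-1}\le\sum_k\big(|\psi_k\chi_{k-1}|+|\psi_{k-1}\chi_k|\big)\le2\|\psi\|\|\chi\|.\qquad\square$$

## 3. Fluctuations in terms of $u$ and $v$

Let $D(z)=\prod_k(z-\lambda_k)$. The function
$$\Psi(\mathbf z,\mathbf w)=\mathbb E\prod_{j=1}^q\frac{D(w_j)\,p_{n-1}(z_j)}{D(z_j)\,p_{n-1}(w_j)}$$
is holomorphic on $(\mathbb C\setminus\mathbb R)^{2q}$.

**Lemma 7.** *If the $2q$ arguments are distinct, then*
$$\Psi(\mathbf z,\mathbf w)=\det\Big[\frac{M(z_i,w_j)}{z_i-w_j}\Big]\Big/\det\Big[\frac1{z_i-w_j}\Big].\tag{6}$$

*Proof.* The function $t\mapsto g_z(t)-g_z(t)D(t)/D(z)$ is a polynomial of degree less than $n$. With $0\le l<n$, row operations therefore give
$$\det\begin{pmatrix}[p_l(\lambda_k)]&[p_l(w_j)]\\ [g_{z_i}(\lambda_k)]&[g_{z_i}(w_j)]\end{pmatrix}=\det[p_l(\lambda_k)]\,\det\Big[\frac1{z_i-w_j}\Big]\prod_j\frac{D(w_j)}{D(z_j)}.$$
The OPE has density $\det[p_l(\lambda_k)]^2/n!$ with respect to $\mu^{\otimes n}$. Multiply the identity by $\det[p_l(\lambda_k)]/n!$ and integrate. By multilinearity in the first $n$ columns, the left side becomes
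$$\det\begin{pmatrix}I&[p_l(w_j)]\\ [h_l(z_i)]&[g_{z_i}(w_j)]\end{pmatrix}=\det\Big[\frac1{z_i-w_j}-\sum_{l<n}h_l(z_i)p_l(w_j)\Big].$$
By (2),
$$1-(z-w)\sum_{l<n}h_l(z)p_l(w)=W_n(p(w),h(z))=p_{n-1}(w)h_{n-1}(z)\big(u(w)-v(z)\big).$$
This equals $1$ at $w=z$, so it equals $M(z,w)p_{n-1}(w)/p_{n-1}(z)$. Formula (6) follows. $\square$

Put $Y=D'/D-p_{n-1}'/p_{n-1}$. Then $X(g_z)=Y(z)-\mathbb EY(z)$, and
$$\mathbb E\prod_{j=1}^qY(z_j)=\partial_{w_1}\cdots\partial_{w_q}\Psi(\mathbf z,\mathbf w)\big|_{\mathbf w=\mathbf z}.\tag{7}$$
For $q=2$, with $M_{ij}=M(z_i,w_j)$, formula (6) reads
$$\Psi=M_{11}M_{22}+\frac{c}{1-c}(M_{11}M_{22}-M_{12}M_{21}),\qquad c=\frac{(z_1-w_1)(z_2-w_2)}{(z_1-w_2)(z_2-w_1)}.$$
For $q=1$ it reads $\Psi=M$. Hence
$$\mathbb EX(g_{z_1})X(g_{z_2})=-\frac{1-M(z_1,z_2)M(z_2,z_1)}{(z_1-z_2)^2}.$$
Taking $z_1=z$ and $z_2=\bar z$ gives the basic identity
$$\mathbb E|X(g_z)|^2=\frac{1-r(z)^2}{4(\operatorname{Im}z)^2}.\tag{8}$$

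### Proof of Theorem 3(a)

The first bound follows from (8). For the second we localize the comparison in [BD, Proposition 5.1], and then decompose dyadically in frequency, as in [SW]. We use the standard formula
$$\mathbb E|X(f)|^2=\tfrac12\iint|f(x)-f(x')|^2K_n(x,x')^2\,d\mu(x)\,d\mu(x').$$

Let $f\in H^2(\mathbb R)$ and $c_k=\sup_{[k-1,k+2]}(|f|+|f'|)$. Label any two points so that $|f(x)|\ge|f(x')|$, and put $k=\lfloor x\rfloor$ and $d=|x-x'|$. Then
$$|f(x)-f(x')|\le2c_k\min(d,1),\qquad|g_{k+i}(x)-g_{k+i}(x')|\ge\frac d{\sqrt2(\sqrt2+d)}\ge\frac{\min(d,1)}4 .$$
Thus, for all $x,x'$,
$$|f(x)-f(x')|^2\le64\sum_{k\in\mathbb Z}c_k^2\,|g_{k+i}(x)-g_{k+i}(x')|^2.$$
By (8) and Sobolev's inequality, $\mathbb E|X(f)|^2\le16\sum c_k^2\le C\|f\|_{H^2}^2$.

Now write $f\in\mathcal B$ as the uniformly convergent sum of its dyadic frequency pieces $f_j$. The image of an OPE under an affine map is an OPE. Apply the last bound to the points $2^j\lambda_k$ and the function $f_j(2^{-j}\cdot)$, whose Fourier transform is supported in $[-2,2]$. This gives $\mathbb E|X(f_j)|^2\le C2^j\|f_j\|_{L^2}^2$. Summing the square roots proves the case $q=2$.

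For higher moments we use [BD, Lemma 2.1], proved in [BD2]. It states that there is a universal $C$ with
$$\log\mathbb Ee^{tX(f)}\le Ct^2\,\mathbb EX(f)^2$$
for bounded real $f$ and real $|t|\le1/(3\|f\|_\infty)$. Take $t=\pm c/\|f\|_{\mathcal B}$ with a small absolute constant $c$, and treat real and imaginary parts separately. $\square$

Let $\mathcal R$ be the linear span of the $g_z$. The Fourier transform of $g_z$ is a multiple of $e^{-iz\xi}$, restricted to the half-line on which it decays. By uniqueness for the Laplace transform, $\mathcal R$ is dense in $H^1$. Since $H^1$ is dense in $\mathcal B$, both $\mathcal R$ and $C_c^\infty$ are dense in $\mathcal B$.

### Scaling limits

Given a scaling, let $u_n,v_n$ be the Weyl functions of the OPE of size $n$ of $\mu_n$. Let $\gamma_n$ be the increasing real affine map that sends $u_n(x_n+i\varepsilon_n)$ to $i$. Define
$$U_n(z)=\gamma_n\big(u_n(x_n+\varepsilon_nz)\big),\qquad V_n(z)=\gamma_n\big(v_n(x_n+\varepsilon_nz)\big).$$
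Define $M_n$ and $r_n$ by (5), with $U_n,V_n$ in place of $u,v$.

The rescaled points $(\lambda_j-x_n)/\varepsilon_n$ form an OPE with Weyl functions $\varepsilon_n^{-1}u_n(x_n+\varepsilon_nz)$ and $\varepsilon_n^{-1}v_n(x_n+\varepsilon_nz)$. The quantities in (5) do not change when one real affine map is applied to both $u$ and $v$. So (6)–(8) hold for the rescaled ensemble with $M_n$ and $r_n$.

On $\mathbb C_+$ put
$$H_n=\phi(U_n)-\phi(\overline{V_n}).$$
This is a holomorphic function minus an antiholomorphic one, so it is harmonic. By (1), $|H_n|\le2r_n\le2$.

**Proposition 8.** *(i) The $M_n$ are locally uniformly bounded on $(\mathbb C\setminus\mathbb R)^2$. If they converge pointwise along a subsequence, then so does $\mathbb EX_n(f)^q$ for all $f\in\mathcal B$ and $q\in\mathbb N$. The limit depends only on $f$, $q$ and $\lim M_n$.*

*(ii) If $H_n\to0$ pointwise on a nonempty open set, then the CLT holds.*

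*Proof.* (i) The holomorphic self-maps of $\mathbb C_+$ that fix $i$ form a compact family. Also
$$|M_n(z,w)-1|\le|U_n(w)-U_n(z)|/|\operatorname{Im}U_n(z)|.$$
This gives local boundedness, so pointwise convergence is locally uniform.

For distinct $z_j$, compute (7) by Cauchy's formula on small disjoint circles around the $z_j$. By (6), $\mathbb E\prod_jY(z_j)$ converges locally uniformly on the set of distinct tuples, and the limit is determined by $\lim M_n$. Every tuple in $(\mathbb C\setminus\mathbb R)^q$ is the centre of a small polydisc whose distinguished boundary consists of distinct tuples: take distinct radii. By Cauchy's formula the convergence extends to all tuples. This proves the claim for $f\in\mathcal R$. Theorem 3(a) and Hölder's inequality extend it to $\mathcal B$.

(ii) Take any subsequence along which $\phi(U_n)$ and $\phi(\overline{V_n})$ converge locally uniformly. One limit is holomorphic, the other is antiholomorphic, and they agree on an open set. So both equal the same constant, which is $0$ because $U_n(i)=i$. Hence $U_n\to i$ and $V_n\to-i$ on $\mathbb C_+$ along the full sequence. It follows that $M_n(z,w)$ tends to $1$ if $z,w$ lie in the same half-plane, and to $0$ otherwise.

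For $w_j$ near $z_j$, the matrix in the numerator of (6) therefore becomes block diagonal. Cauchy's determinant formula shows that $\Psi$ tends to
$$\prod_{\{i,j\}}\frac{(z_i-w_j)(z_j-w_i)}{(z_i-z_j)(w_j-w_i)}=\prod_{\{i,j\}}\Big(1-\frac{(w_i-z_i)(w_j-z_j)}{(z_i-z_j)(w_i-w_j)}\Big),$$
where the product is over pairs with $z_i,z_j$ in opposite half-planes.

Put $\Gamma(z,w)=-(z-w)^{-2}$ for $z,w$ in opposite half-planes, and $\Gamma(z,w)=0$ otherwise. By (7),
$$\mathbb E\prod_jY(z_j)\to\sum_{\text{perfect matchings}}\ \prod_{\{i,j\}\text{ matched}}\Gamma(z_i,z_j).$$
In particular $\mathbb EY(z)\to0$. The right side is Wick's formula with covariance $\Gamma$. The bilinear form associated with $\sigma_f^2$, evaluated at $(g_z,g_w)$, equals
$$\frac1{4\pi^2}\Big(\int g_zg_w\,dx\Big)^2=\Gamma(z,w)$$
by residues. So the moments of $X_n(f)$ converge to those of $N(0,\sigma_f^2)$ for real $f\in\mathcal R$. By Theorem 3(a) the same holds for real $f\in\mathcal B$. The Gaussian law is determined by its moments. $\square$

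**Proof of Theorem 3(b).** If the variance condition holds, (8) gives $r_n\to0$ on an open set, and Proposition 8(ii) applies. Conversely, the CLT for $\operatorname{Re}g_z$ and $\operatorname{Im}g_z$ gives $\mathbb E|X_n(g_z)|^2\to\Gamma(z,\bar z)=1/(4(\operatorname{Im}z)^2)$. $\square$

## 4. Proof of Theorem 1

Let $m(z)=h_0(z)=\int g_z\,d\mu$, which maps $\mathbb C_+$ into $\mathbb C_-$. For almost every real $t$ it has a finite boundary value $m(t)$, with $\operatorname{Im}m(t)=-\pi\mu'(t)$. Let $\omega_z$ be the Poisson measure on $\mathbb R$ of the point $z\in\mathbb C_+$. Put
$$z_n=x_0+i\varepsilon_n,\qquad\tau_n=\overline{m(z_n)}\in\mathbb C_+ .$$
Since $x_0$ is a Lebesgue point, $\operatorname{Im}\tau_n\to\pi\mu'(x_0)>0$.

Let $\psi$ be the solution at $z$ with $\psi_{-1}=1$ and $\psi_0=\tau_n$, and put $\tilde u_n(z)=[\psi]_n$. For $z\in\mathbb C_+$ we have $F_n(\psi)\ge F_0(\psi)=\operatorname{Im}\tau_n$. So $\tilde u_n$ is a holomorphic self-map of $\mathbb C_+$. Set $\tilde U_n(z)=\gamma_n(\tilde u_n(x_0+\varepsilon_nz))$. We show that $\tilde U_n$ is close to both $U_n$ and $\overline{V_n}$.

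**Step 1: $\phi(U_n)-\phi(\tilde U_n)\to0$ on $\mathbb C_+$.** Fix $s>0$ and take $z=x_0+is\varepsilon_n$. The $p_k$ have only real zeros, so $|p_k(z)|\ge|p_k(x_0)|$. By (3), $F_n(p)\ge s\varepsilon_nK_n(x_0,x_0)$. Since $W(p,\psi)=1$, Lemma 6 with $l=0$ gives
$$\rho\big(u_n(z),\tilde u_n(z)\big)\le\frac1{2\sqrt{s\varepsilon_nK_n(x_0,x_0)\operatorname{Im}\tau_n}}.$$
If $\operatorname{supp}\mu\subset[-A,A]$, then $a_k\le A$ for $k\ge1$, and Lemma 6 also gives the bound $A/(s\varepsilon_n(n-1))$.

Under either hypothesis of the theorem, the uniformly bounded holomorphic functions $\phi(U_n)-\phi(\tilde U_n)$ therefore tend to $0$ on the positive imaginary axis. By Vitali's theorem they tend to $0$ on $\mathbb C_+$.

**Step 2: $m$ is nearly constant on the boundary.** Let
$$\theta_n=\frac{m-\overline{\tau_n}}{m-\tau_n},\qquad R_n(t)=\frac{\pi\mu'(t)}{\operatorname{Im}\tau_n}.$$
The function $\theta_n$ is holomorphic on $\mathbb C_+$, is bounded by $1$, and vanishes at $z_n$. Direct computation gives
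$$1-|\theta_n(t)|^2=R_n(t)\,|1-\theta_n(t)|^2\quad\text{for almost every }t.\tag{9}$$
Since $\int\theta_n\,d\omega_{z_n}=0$, we have $\int|1-\theta_n|^2d\omega_{z_n}=1+\int|\theta_n|^2d\omega_{z_n}$. Subtracting the integral of (9) yields
$$2\int|\theta_n|^2d\omega_{z_n}=\int(1-R_n)|1-\theta_n|^2d\omega_{z_n}\le\frac4\pi\int\frac{\big(1-R_n(x_0+\varepsilon_ns)\big)_+}{1+s^2}\,ds .$$
By the Lebesgue point condition, $R_n(x_0+\varepsilon_ns)\to1$ locally in measure. The numerator is at most $1$, so
$$\int|\theta_n|^2d\omega_{z_n}\to0.\tag{10}$$

**Step 3: $\phi(\tilde U_n)-\phi(\overline{V_n})\to0$ on $\mathbb C_+$.** Let $T_z=\Phi_{n-1}\circ\dots\circ\Phi_0$. Then $\tilde u_n(z)=T_z(\tau_n)$ and $v_n(z)=T_z(m(z))$. For real $t$, the map $T_t$ is a real Möbius automorphism of $\mathbb C_+$. So for almost every $t$ with $\mu'(t)>0$,
$$\rho\big(\tilde u_n(t),\overline{v_n(t)}\big)=\rho\big(\tau_n,\overline{m(t)}\big)=|\theta_n(t)|.$$
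For almost every other $t$, (9) gives $|\theta_n(t)|=1$.

By (1), the bounded harmonic function $\phi(\gamma_n(\tilde u_n))-\phi(\gamma_n(\overline{v_n}))$ therefore has boundary values of modulus at most $2|\theta_n|$ almost everywhere. For fixed $z\in\mathbb C_+$ we have $\omega_{x_0+\varepsilon_nz}\le C_z\,\omega_{z_n}$, with $C_z$ independent of $n$. The Poisson formula and (10) give
$$\big|\phi(\tilde U_n(z))-\phi(\overline{V_n(z)})\big|\le2C_z\int|\theta_n|\,d\omega_{z_n}\to0 .$$

Steps 1 and 3 show that $H_n\to0$ on $\mathbb C_+$. Proposition 8(ii) completes the proof. $\square$

## 5. Proof of Theorem 2

By Proposition 8(i) and Montel's theorem, it suffices to show that $M_n-M_n^0\to0$ pointwise. Fix $z'\in\mathbb C_+$, and put $z=x_n+\varepsilon_nz'$ and $y=\operatorname{Im}z$. Write $u,v,u^0,v^0$ for the Weyl functions at $z$. Put $\hat v=v/a_n^2$ and $\hat v^0=v^0/(a_n^0)^2$.

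**Step 1: $\rho(u,u^0)\to0$ and $\rho(\hat v,\hat v^0)\to0$.** Fix $L$ and let $\ell=\lfloor L/\varepsilon_n\rfloor$. Index the Jacobi matrix by $k\ge0$, with diagonal entries $b_{k+1}$. Let $J_-$ and $J_+$ be its restrictions to $[n-\ell,n-1]$ and $[n,n+\ell-1]$, and put
$$G_-=\big((J_--z)^{-1}\big)_{n-1,n-1},\qquad G_+=\big((J_+-z)^{-1}\big)_{n,n}.$$

A nonzero solution with $\psi_{n-\ell-1}=0$ satisfies $(J_--z)\psi=-a_n\psi_ne_{n-1}$. So $[\psi]_n=-1/G_-$. Similarly, a nonzero solution with $\chi_{n+\ell}=0$ has $[\chi]_n=-a_n^2G_+$. Since $F_{n-\ell}(\psi)=F_{n+\ell}(\chi)=0$, Lemma 6 and (3) give, for large $n$,
$$\rho(u,-1/G_-)\le\frac{A+1}{y(\ell-1)},\qquad\rho(\hat v,-G_+)\le\frac{A+1}{y(\ell-1)}.$$
The same bounds hold for $\mu_n^0$.

For a self-adjoint matrix $J$ and a vector $e$,
$$\operatorname{Im}\langle e,(J-z)^{-1}e\rangle=y\|(J-z)^{-1}e\|^2=y\|(J-\bar z)^{-1}e\|^2.$$
The resolvent identity therefore gives
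$$|G_\pm-G_\pm^0|\le y^{-1}\|J_\pm-J_\pm^0\|\sqrt{\operatorname{Im}G_\pm\operatorname{Im}G_\pm^0}.$$
By (1) and the hypothesis, $\rho(G_\pm,G_\pm^0)\le\|J_\pm-J_\pm^0\|/(2y)\to0$. So the upper limits of $\rho(u,u^0)$ and $\rho(\hat v,\hat v^0)$ are at most $2(A+1)/(L\operatorname{Im}z')$. Let $L\to\infty$.

**Step 2: comparison of $M_n$ and $M_n^0$.** Step 1 implies
$$u^0-u=o(\operatorname{Im}u),\qquad\hat v^0-\hat v=o(|\operatorname{Im}\hat v|).$$
By (4), $|\hat v|\le1/y$ and
$$|u-v|\ge\operatorname{Im}u+|\operatorname{Im}v|\ge y(1+a_n^2|\hat v|^2)\ge\max(y,\,2ya_n|\hat v|).$$
With $\delta=|a_n-a_n^0|=o(y)$, it follows that
$$|(a_n^0)^2-a_n^2|\,|\hat v|\le(2a_n\delta+\delta^2)|\hat v|\le\Big(\frac\delta y+\frac{\delta^2}{y^2}\Big)|u-v|.$$
Since $|\hat v^0|\le2|\hat v|$ for large $n$, we obtain
$$v^0-v=a_n^2(\hat v^0-\hat v)+\big((a_n^0)^2-a_n^2\big)\hat v^0=o(|u-v|).$$
Hence $u^0-v^0=(1+o(1))(u-v)$. By conjugation these estimates also hold in $\mathbb C_-$.

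Let $w=x_n+\varepsilon_nw'$ with $w'\notin\mathbb R$ fixed. Harnack's inequality gives $|\operatorname{Im}u(w)|\le C|\operatorname{Im}u(z)|$. Therefore
$$u^0(w)-u^0(z)=u(w)-u(z)+o(|u(z)-v(z)|).$$
Now (5) and the local boundedness of $M_n$ give $M_n^0(z',w')-M_n(z',w')\to0$. $\square$

## 6. Proof of Theorem 4

After an affine change of variable we may assume $x_n=0$ and $\varepsilon_n=1$. Fix a point $t$ as in the hypothesis, and write $\delta_n=\delta_n(t)\to0$.

For $f\in C_c^\infty$, the sums $S_n(f)=\sum_jf((\lambda_j-t)/\delta_n)$ converge in distribution. By Theorem 3(a) their centred fourth moments are bounded. Tightness then forces their means to be bounded. So the variances converge to that of the sine process:
$$\mathbb E|S_n(f)-\mathbb ES_n(f)|^2\to\frac1{4\pi^2}\int\min(|\xi|,2\pi)\,|\hat f(\xi)|^2d\xi .$$
By Theorem 3(a) and density, this holds for all $f\in\mathcal B$. For $f=g_z$ with $y=\operatorname{Im}z>0$, the limit is
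$$\int_0^\infty\min(\xi,2\pi)e^{-2y\xi}d\xi=\frac{1-e^{-4\pi y}}{4y^2}.$$
So (8) gives $r_n(t+\delta_nz)\to e^{-2\pi\operatorname{Im}z}$ for every $z\in\mathbb C_+$.

By a diagonal argument, choose $L_n\to\infty$ so slowly that $\delta_n'=L_n\delta_n\to0$ and $r_n(t+\delta_n'z)\to0$ for all $z$ in a countable dense subset of $\mathbb C_+$. Then $H_n(t+\delta_n'z)\to0$ for these $z$.

Let $H_n^*$ be the boundary function of $H_n$, so that $|H_n^*|\le2$. The Poisson kernels of a dense set of points span a dense subspace of $L^1(\mathbb R)$. Hence the functions $s\mapsto H_n^*(t+\delta_n's)$ tend to $0$ weak-$*$ in $L^\infty$. Their integrals from $0$ to $s$ are uniformly Lipschitz in $s$, so they tend to $0$ uniformly on $[-1,1]$. Let $I_n(t)$ be the dyadic interval containing $t$ with length in $(\delta_n'/2,\delta_n']$. We have shown that, for almost every $t$,
$$|I_n(t)|\to0,\qquad\frac1{|I_n(t)|}\int_{I_n(t)}H_n^*\to0.\tag{11}$$

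Fix a dyadic interval $I$ and $\eta>0$. Let $\Omega_n$ be the union of the dyadic subintervals of $I$ on which the average of $H_n^*$ has modulus at most $\eta$. It is the disjoint union of the maximal such intervals, so $|\int_{\Omega_n}H_n^*|\le\eta|I|$. By (11), almost every $t\in I$ lies in $\Omega_n$ for all large $n$. Thus $|I\setminus\Omega_n|\to0$.

Since $\eta$ is arbitrary, $\int_IH_n^*\to0$ for every dyadic $I$. So $H_n^*\to0$ weak-$*$, and $H_n\to0$ on $\mathbb C_+$. Apply Proposition 8(ii). $\square$

## 7. Proof of Theorem 5

**(a)** Write $x_0=2\cos\kappa$ with $0<\kappa<\pi$. Fix $z'\in\mathbb C_+$ and $L$. Put $z=x_0+\varepsilon_nz'$ and $\ell=\lfloor L/\varepsilon_n\rfloor$.

The fixed points $\zeta_k^\pm$ of $\Phi_k$ solve $\zeta^2-(z-b_{k+1})\zeta+a_k^2=0$. They are smooth functions of $(z,a_k,b_{k+1})$ near $(x_0,1,0)$, where they equal $e^{\pm i\kappa}$. By hypothesis,
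$$\sum_{|k-n|\le\ell}\rho(\zeta_k^\pm,\zeta_{k+1}^\pm)\to0.$$

Let $\psi$ be a solution with $[\psi]_{n-\ell}=\zeta_{n-\ell}^+$. Since $\Phi_k$ maps $\mathbb C_+$ into itself and fixes $\zeta_k^+$,
$$\rho([\psi]_{k+1},\zeta_{k+1}^+)\le\rho([\psi]_k,\zeta_k^+)+\rho(\zeta_k^+,\zeta_{k+1}^+).$$
Summing shows that $[\psi]_n\to e^{i\kappa}$. By Lemma 6, $\limsup\rho(u_n(z),[\psi]_n)\le1/(L\operatorname{Im}z')$. Letting $L\to\infty$ gives $u_n(z)\to e^{i\kappa}$.

The inverse $\Phi_k^{-1}(\zeta)=a_k^2/(z-b_{k+1}-\zeta)$ maps $\mathbb C_-$ into itself. The same argument, run backwards from $\zeta_{n+\ell}^-$, gives $v_n(z)\to e^{-i\kappa}$. So $r_n(z')\to0$, and Proposition 8(ii) applies.

**(b)** By [KS, Theorem 1], $\sum d_k^2<\infty$ implies $\int_{-2}^2\sqrt{4-x^2}\,\log\mu'(x)\,dx>-\infty$. So $\mu'>0$ almost everywhere on $(-2,2)$. The support is compact and almost every point is a Lebesgue point, so Theorem 1 applies.

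**(c)** We first construct small perturbations of the free Jacobi matrix with a gap at a prescribed place. Following von Neumann and Wigner, we prescribe the solutions.

Let $0<\kappa<\pi$, and let $\eta>0$ be smaller than a suitable absolute constant. Put $E=2\cos\kappa$, $s=\sin\kappa$ and $\delta=\eta s$. Define
$$\psi_k=e^{\delta k}\sin((k+1)\kappa),\qquad\chi_k=e^{-\delta k}\cos((k+1)\kappa),\qquad\Delta_{k,j}=\psi_k\chi_{k-j}-\psi_{k-j}\chi_k .$$
For $j=1,2$ we have $\Delta_{k,j}=\sin(j\kappa)+O(\delta)$. For $k\ge0$ set
$$\tilde a_k=\frac s{\Delta_{k,1}}=1+O(\eta),\qquad\tilde b_{k+1}=E-\frac{\tilde a_k\tilde a_{k+1}\Delta_{k+1,2}}s=O(\eta).$$
All implied constants are absolute.

The identity $\Delta_{k,1}\psi_{k+1}-\Delta_{k+1,2}\psi_k+\Delta_{k+1,1}\psi_{k-1}=0$ holds for $\psi$, and likewise for $\chi$. So both sequences solve the recurrence with these coefficients at $E$. Their Wronskian is $s$, and $\psi_{-1}=0$. The corresponding Jacobi matrix $\tilde J$ therefore satisfies
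$$\big((\tilde J-E)^{-1}\big)_{jk}=-\psi_{\min(j,k)}\chi_{\max(j,k)}/s.$$
These entries are at most $e^{-\delta|j-k|}/s$ in modulus, so the inverse has norm at most $C/(\delta s)$. Hence the spectral measure $\nu_{E,\eta}$ of $\tilde J$ gives no mass to
$$\{x:|x-E|<c\,\eta\,(4-E^2)\},\tag{12}$$
where $c>0$ is an absolute constant.

Now take $N_1$ large, and put
$$N_{j+1}=N_j+2\lceil N_j^\beta\log N_j\rceil,\qquad n_j=\tfrac12(N_j+N_{j+1}),\qquad\eta_j=n_j^{-\beta}.$$
Given $E_j\in(-2,2)$, let $\mu$ have the coefficients of $\nu_{E_j,\eta_j}$ for $N_j\le k<N_{j+1}$, and let $a_k=1$, $b_k=0$ for $k<N_1$. Since $N_{j+1}/N_j\to1$, we have $d_k=O(k^{-\beta})$.

Suppose that $x_0\in(-2,2)$ and that $|E_j-x_0|=o(\eta_j)$ along a subsequence. Let $f\in C_c^\infty$ be real, nonzero and supported sufficiently close to $0$. By (12), along this subsequence the statistic $X_{n_j}(f)$ for $(\nu_{E_j,\eta_j},x_0,\eta_j)$ eventually vanishes identically. For each $L$, the window $|k-n_j|\le L/\eta_j$ eventually lies in $[N_j,N_{j+1})$. Theorem 2, applied along the subsequence, gives $\mathbb EX_{n_j}(f)^2\to0$ for $(\mu,x_0,n_j^{-\beta})$. Since $\sigma_f>0$, the CLT fails at $x_0$.

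Taking $E_j=x_0$ proves the first assertion. If $\beta\le1/2$, then
$$\sum_j\eta_j\asymp\sum_{k\ge N_1}\frac1{k^{2\beta}\log k}=\infty .$$
Choose positive $\eta_j'=o(\eta_j)$ with $\sum\eta_j'=\infty$. Then choose the $E_j$ so that the intervals $(E_j-\eta_j',E_j+\eta_j')$ cover every point of $(-2,2)$ infinitely often. For this $\mu$, the CLT fails at every $x_0\in(-2,2)$. $\square$
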